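\documentclass{elsarticle}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\s{\mathbb S}
\def\B{\mathbb B}
\def\D{\mathbb D}
\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\cK{\mathcal K}
\def\cP{\mathcal P}
\def\cV{\mathcal V}
\def\e{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\begin{frontmatter}

\title{A Converse to Milnor's Fibration Theorem for Real Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n>k\ge2$, let $K$ be a non-empty submanifold of codimension $k$ in
$\s^{n-1}$, and let $\phi\colon\s^{n-1}\setminus K\to\s^{k-1}$ be a fibre bundle
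which near $K$ is the angular coordinate of a tubular neighbourhood. We prove
that $\phi$ is the Milnor fibration of a polynomial map
$f\colon(\R^n,0)\to(\R^k,0)$ with an isolated critical point. The map can be
chosen $d$-regular, with $\phi$ corresponding to $f/|f|$, and with equivalent
fibrations on the sphere and on the Milnor tube. Thus every Neuwirth--Stallings
pair with non-empty link is algebraic, in all dimensions and codimensions. The
case $(n,k)=(4,2)$ is the conjecture of Benedetti and Shiota.
\end{abstract}

\end{frontmatter}

\section*{Introduction}

Milnor's theorem attaches a fibred link to every isolated critical point of a
real map. This article determines which fibred links arise.

Let $f\colon(\R^n,0)\to(\R^k,0)$, $n>k\ge2$, be real analytic with an isolated
critical point. Put $V=f^{-1}(0)$ and assume $\dim V>0$. Let $\B_\e$ be a small
ball around $0$, with boundary $\s_\e$, and let $K_\e=V\cap\s_\e$. By
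\cite[\S11]{Mi}, for $\e\gg\eta>0$ there is a fibre bundle
\begin{equation}\label{tube}
f\colon\B_\e\cap f^{-1}(\partial\D_\eta)\longrightarrow\partial\D_\eta,
\end{equation}
the Milnor--L\^e fibration, and pushing it out to the sphere gives a fibre bundle
\begin{equation}\label{sphere}
\phi\colon\s_\e\setminus K_\e\longrightarrow\s^{k-1}.
\end{equation}
Unlike in the complex case, $f/|f|$ need not fibre $\s_\e\setminus K_\e$.
Cisneros-Molina, Seade and Snoussi \cite{CSS,CSS2} showed that it does when $f$
is \emph{$d$-regular}, that is, when the inverse images of the lines through $0$,
which form the canonical pencil of $f$, are transverse to all small spheres.

Following Looijenga \cite{Lo}, a \emph{Neuwirth--Stallings pair} is a closed
submanifold $K\subset\s^{n-1}$ of codimension $k$, with a smooth fibre bundle
$\phi\colon\s^{n-1}\setminus K\to\s^{k-1}$ which has the form
$(a,y)\mapsto y/|y|$ on some tubular neighbourhood $K\times\D^k$. The bundle
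\eqref{sphere} is one. The difficulty of finding examples, pointed out in
\cite[p.~100]{Mi}, leads to the question whether all such pairs come from
singularities.

Looijenga realised the pairs which are equivariant under the antipodal map, and
hence the connected sum of any pair with a suitably oriented copy of itself.
This is the construction used in \cite{CL,AHSS} to find the dimensions in which
non-trivial singularities exist. Akbulut and King \cite{AK} proved that all links
in $\s^3$, and many in higher dimensions, are algebraic in the weaker sense in
which critical points off $V$ are allowed. Benedetti and Shiota \cite{BS}
conjectured that every fibred link in $\s^3$ is the link of an isolated critical
point. This has been proved for particular families; see \cite{Pe,Ru,Bo}, and
\cite{Su} for a recent account. We prove the general statement.

\begin{Thm}[\bf Realisation Theorem]\label{main}
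Let $n>k\ge2$ and let $(\s^{n-1},K,\phi)$ be a Neuwirth--Stallings pair with
$K\neq\emptyset$. There is a polynomial map $f\colon(\R^n,0)\to(\R^k,0)$ such
that, for all sufficiently small $\e>0$:
\begin{enumerate}[\bf i)]
\item $f$ has no critical point in $\B_\e\setminus\{0\}$.
\item $f$ is $d$-regular for the Euclidean metric.
\item There is an orientation preserving diffeomorphism
$h\colon\s^{n-1}\to\s_\e$ with $h(K)=K_\e$ and $\frac f{|f|}\circ h=\phi$.
\item For $\e\gg\eta>0$, the fibration \eqref{tube} is equivalent to the
restriction of $f/|f|$ to $\s_\e\cap\{|f|\ge\eta\}$.
\end{enumerate}
\end{Thm}

For $(n,k)=(4,2)$ this gives the conjecture of \cite{BS}:

\begin{Cor}
Every fibred link in $\s^3$ is the link of an isolated critical point of a
polynomial map $f\colon\R^4\to\R^2$ whose open book is given by $f/|f|$.
\end{Cor}

The theorem also applies, for instance, to fibred knots of every dimension, and
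to the generalised Hopf links which fibre $\s^{2k-1}$ over $\s^{k-1}$
\cite{AHSS,FP}. Applied to \eqref{sphere}, it shows that $d$-regularity puts no
restriction on the topology:

\begin{Cor}
The fibration \eqref{sphere} of any real analytic germ with an isolated critical
point and $\dim V>0$ is equivalent to the fibration $g/|g|$ of a $d$-regular
polynomial germ $g$ with an isolated critical point.
\end{Cor}

We do not treat empty links, that is, fibrations of a sphere over a sphere.

The obstacle to Theorem~\ref{main} is parity: the leading terms of a polynomial
are even or odd, and the given pair has no symmetry. We cut the sphere into many
horizontal layers. One carries the given pair and the others are trivial
(Section~\ref{s:prelim}). The layers lie along the sheets of a real hypersurface,
and as the sphere shrinks most pieces of sheets collide in pairs. Symmetry is
needed only on the remaining pieces. Section~\ref{s:formal} shows that, to first
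order along vertical lines, it can be achieved up to cobordism.
Section~\ref{s:towers} turns a suitable system of sheets into a polynomial map.
The sheets are built in Sections~\ref{s:slow} and~\ref{s:cob}, and the proof is
assembled in Section~\ref{s:proof}.

The use of cobordism against parity goes back to \cite{AK}. The zigzags of
Section~\ref{s:slow} are inspired by wrinkling, in particular by the multi-valued
holonomic approximation of \cite{dPT}. The Appendix is modelled on Belyi's theorem
\cite{Be}, and its estimates use holomorphic extensions of cells, as in \cite{BN}.

\section{Preliminaries}\label{s:prelim}

\subsection{Regular maps}

A smooth map $g\colon M\to\R^k$ is \emph{regular} at $x$ if $g(x)$ and the image
of $dg_x$ span $\R^k$. So $g$ is regular everywhere when $0$ is a regular value
and $g/|g|$ is a submersion off $g^{-1}(0)$. By Ehresmann's theorem a regular map
on $\s^{n-1}$ defines a Neuwirth--Stallings pair. Every pair arises in this way:
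multiply $\phi$ by a positive function equal to $|y|$ near $K$. Two maps are
\emph{equivalent} if $g_1=a\cdot g_0\circ h$, with $a$ a positive smooth function
and $h$ a diffeomorphism. Then $h$ matches their links and their fibrations.

\begin{lemma}\label{moser}
The members of a smooth path $g_s$ of regular maps, constant outside a compact
set, are equivalent, with $a=1$ and $h=\mathrm{id}$ outside a compact set.
\end{lemma}

\begin{proof}
Solve $\partial_sg_s=a_sg_s+dg_s(\xi_s)$ with $a_s,\xi_s$ compactly supported,
and integrate $-\xi_s$.
\end{proof}

\subsection{Layers}

Until Section~\ref{s:proof} we assume $n\ge k+2$. Put $m=n-1$ and let
$H\subset\R^m$ be the unit sphere, which is simply connected. We write $x'$ for
the first $k$ coordinates of a vector $x$.

\begin{definition}
A \emph{layer} is a smooth map $L\colon H\times\R\to\R^k$ with $L(x,w)=wx'$ for
$|w|\ge R$, for some $R$. It is \emph{linear} if $L(x,w)=M(w)x$ with all the
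matrices $M(w)$ surjective. It is \emph{trivial} if it is equivalent to a linear
layer, with $a=1$ and $h=\mathrm{id}$ outside a compact set.
\end{definition}

In a family of layers $R$ is always fixed. Linear layers are regular, and they
exist since $m>k$; we fix one and call it $\Lambda$. By Lemma~\ref{moser}, a
layer which is $C^1$-close to a trivial one is trivial.

Identify $H\times\R$ with $\s^{n-1}$ minus the poles, by radial projection. After
multiplication by a positive function, a layer extends to the sphere as
$\xi\mapsto\pm\xi'$ near the poles. We call this map its \emph{closure}.

\begin{lemma}\label{closure}
A regular map $g\colon\s^{n-1}\to\R^k$ with $g^{-1}(0)\ne\emptyset$ is equivalent
to the closure of a regular layer.
\end{lemma}

\begin{proof}
Take two points of $g^{-1}(0)$. They have charts, of any prescribed orientation,
whose first $k$ coordinates are $g$ and $-g$ respectively. By the disc theorem,
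a diffeomorphism of the sphere matches these charts with the standard ones near
the poles.
\end{proof}

We extend layers to be positively homogeneous of degree one in
$x\in\R^m\setminus\{0\}$. Regularity then means that the $k\times n$ matrix
$dL=(\partial_xL,\partial_wL)$ is surjective. For $u\in H$, let $\cE_u$ be the
space of layers which are regular along the line $\{u\}\times\R$.

\begin{lemma}\label{complete}
Every $L\in\cE_u$ coincides with a trivial layer on $U\times\R$, for some
neighbourhood $U$ of $u$.
\end{lemma}

\begin{proof}
Put $l(w)=L(u,w)$ and $N(w)=\partial_xL(u,w)$, so that $Nu=l$. We look for linear
forms $\beta(w)$ on $\R^m$, vanishing on $u$ and zero for large $|w|$, such that
$M=N-\dot l\beta$ is always surjective. For fixed $w$, the forms which fail are
the $\beta=\lambda N$, where $\lambda$ is a covector with $\lambda\dot l=1$ and
$\lambda l=0$. They form an affine subspace, possibly empty, of dimension at most
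$k-1$, and at most $k-2$ unless $l=0\ne\dot l$. All the forms vanishing on $u$
make up a space of dimension $m-1\ge k$. So the set of good forms is non-empty,
and it is connected except for a discrete set of $w$. We obtain $\beta$ by taking
constant good forms on short intervals and joining them near non-exceptional
values of $w$.

Let $\chi$ be a cut-off function with small support, equal to $1$ near $u$. Then
\[
T(x,w)=M\bigl(w+\chi(x)\beta(w)x\bigr)\,x
\]
is a trivial layer with the same $1$-jet as $L$ along the line. If $\chi_1$ is a
cut-off function rescaled to a small enough neighbourhood of $u$, the layer
$T+\chi_1(L-T)$ is $C^1$-close to $T$, hence trivial.
\end{proof}

\section{Symmetric formal layers}\label{s:formal}

A \emph{formal layer} is a continuous family $S_u\in\cE_u$, $u\in H$. A regular
layer is regarded as a constant formal layer. For $\theta=\pm1$ we have an
involution on layers,
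\[
L^\theta(x,w)=-\theta\,L(-x,\theta w).
\]
A formal layer is \emph{$\theta$-symmetric} if $S_{-u}=S_u^\theta$.

Fix $u_0\in H$ and put $\cE=\cE_{u_0}$. Suppose that $S$ is constant near $u_0$,
and let $\beta\in\pi_{m-1}(\cE,S_{u_0})$. A compact subset of $\cE$ lies in $\cE_u$
for all $u$ in a small disc $D$ around $u_0$. So we may replace $S|_D$ by a
representative of $\beta$. We call the result $S+\beta$.

\begin{proposition}\label{formal}
The space $\cE$ is weakly equivalent to a connected loop space. For every regular
layer $A$ there are a sign $\theta$, a smooth $\theta$-symmetric formal layer $S$
constant near $u_0$, and classes $\beta,\beta_0$, such that $S+\beta$ is homotopic
to $A$, $S+\beta_0$ is homotopic to $\Lambda$, and $\beta$ has image zero in
$H_{m-1}(\cE;\F_2)$.
\end{proposition}

\begin{proof}
Let $\cV\simeq O(n)/O(n-k)$ be the space of surjective $k\times n$ matrices. It is
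simply connected. Let $\cP_u$ be the space of paths $\R\to\cV$ which agree with
$d(wx')_{(u,w)}$ for large $|w|$. These are the fields of regular $1$-jets along
$\{u\}\times\R$. Regularity is an open relation, invariant under diffeomorphisms.
By Gromov's theorem, such a relation satisfies the parametric and relative
$h$-principle near any polyhedron of positive codimension \cite[\S7.2]{EM}. For
the line it gives the following.

\begin{quote}
Let $B$ be a disc. A continuous family of paths in $\cP_{u(b)}$, $b\in B$, which
over $\partial B$ is induced by a family of layers, can be deformed relative to
$\partial B$ into one induced by layers over all of $B$.
\end{quote}

\noindent
Indeed, over a disc we can rotate $u(b)$ to a fixed point, and the layers with the
same $1$-jet along the line as a given local solution form a non-empty affine
space. Applying this cell by cell, we see that $\cE\to\cP_{u_0}$ is a weak
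equivalence, and that formal layers and sections of $\bigcup_u\cP_u\to H$ have the
same homotopy classes. Using the cells of $H/\pm1$, we see that a symmetric
section is homotopic to a symmetric formal layer. The latter can be approximated
by a smooth one which is constant near $\pm u_0$.

Let $I\in\cV$ be the projection on the first $k$ coordinates. A linear deformation
of the ends identifies $\cP_u$, up to homotopy, with the paths from $-I$ to $I$.
Thus $\cE\simeq\Omega\cV$, and sections become maps $c\colon\s^{n-1}\to\cV$ taking
the poles to $\pm I$. They are classified by $\pi_{n-1}(\cV)$, and passing from
$S$ to $S+\beta$ adds $\beta$. (For $k=2$ compare Rudolph's invariant \cite{Ru}.)
Let $R_\xi$ be the reflection in $\xi^\perp$, and $R$ the reflection in the last
coordinate. The symmetry conditions read
\[
c(-x,w)=c(x,w)R\quad(\theta=1),\qquad c(-\xi)=-c(\xi)\quad(\theta=-1).
\]
Both are preserved when $c$ is multiplied on the right by $\Gamma(\xi)=R_\xi R$.
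This adds to $[c]$ the class $\gamma=[I\Gamma]$.

Let $\alpha\in\pi_{n-1}(\cV)$ be the class of $A$. By the degree of a class we mean
the degree of its first row. We claim that there is a symmetric $c$ such that
$\alpha-[c]$ has even degree. If $\deg\alpha$ is even, take $c(x,w)=(M(w),0)$, with
$M$ a path of surjective $k\times m$ matrices, and $\theta=1$. Suppose that
$\deg\alpha$ is odd. The first row pulls $T\s^{n-1}$ back to a bundle with a
non-vanishing section, so $n$ is even, and then $\deg\gamma=\pm2$. Hence some class
has degree one, and $\s^{n-1}$ has $k-1$ independent vector fields. By Adams'
theorem \cite{Ad}, $k$ is at most the Hurwitz--Radon number of $n$. So there is a
\emph{linear} map $c\colon\R^n\setminus\{0\}\to\cV$, which we normalise to take the
north pole to $I$. It has degree $\pm1$ and is symmetric with $\theta=-1$. This
proves the claim.

We now use coefficients in $\F_2$. The group $H^{n-1}(\cV)$ is spanned by products
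and by the class pulled back from $\s^{n-1}$ \cite{Bor}. So $\alpha-[c]$ has image
zero in $H_{n-1}(\cV)$. The cohomology of $\cV_\infty=O/O(n-k)$ is a polynomial
algebra \cite{Bor}. By the Eilenberg--Moore spectral sequence,
$H^*(\Omega\cV_\infty)$ is generated as an algebra by cohomology suspensions. Since
products vanish on a sphere, $\alpha-[c]$ has image zero in
$H_{n-2}(\Omega\cV_\infty)$. The pair $(\cV_\infty,\cV)$ is $(n-1)$-connected, and
$\pi_n(\cV_\infty,\cV)$ is generated by a class with boundary $\gamma$
\cite[\S23]{St}. By the relative Hurewicz theorem, the kernel of
$H_{n-2}(\Omega\cV)\to H_{n-2}(\Omega\cV_\infty)$ is spanned by the image of
$\gamma$. Replacing $c$ by $c\Gamma$ if necessary, we get that $\beta=\alpha-[c]$
has image zero in $H_{n-2}(\Omega\cV)$. Take $S$ in the class of $c$, and
$\beta_0=[\Lambda]-[c]$.
\end{proof}

\section{Towers and polynomial maps}\label{s:towers}

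\subsection{Towers}

Write the points of $\R^n$ as $(X,z)$, with $X=tx$, $t=|X|$ and $x\in H$. Grade
$\cA=\R[x,t,t^{-1}]/(|x|^2-1)$ modulo $2$ by declaring $x$ and $t$ odd; $z$ is
even. An even element of $\cA[z]$ becomes a polynomial in $(X,z)$ after
multiplication by a high even power of $t$.

All estimates are for $t\to0$, uniformly in the other variables. We use without
comment that a positive semialgebraic function of $t$ lies between $t^L$ and
$t^{-L}$ for some $L$.

\begin{definition}
A \emph{tower} is a sequence of variables $r_1,\dots,r_h$, each even or odd, and of
equations $E_c\in\cA[r_1,\dots,r_c]$, each even or odd, of odd degree at least $3$
in $r_c$ and with constant leading coefficient. We require that for small $t>0$,
after substituting any real solution of $E_1=\dots=E_{c-1}=0$ as a function of
$(x,t)$, the real roots of $E_c$ are simple and
\begin{equation}\label{tame}
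|t\partial_tE_c|\le C|E_c|\qquad\text{at all real $r_c$ with }\partial E_c/\partial r_c=0,
\end{equation}
for a constant $C>0$.
\end{definition}

The real solutions form an odd number of smooth \emph{sheets} $r^j(x,t)$ over
$H\times(0,t_0)$. Condition \eqref{tame} is what will keep critical points from
appearing between the layers.

A \emph{function on the tower} is a collection of smooth functions
$\varphi^j(x,t)$, one for each sheet. Those given by elements of $\cA[r]$ are
called \emph{polynomials}. With $d$ the differential along $H$, put
\[
\norm\varphi=\limsup_{t\to0}\,\max_{j,x}\,\bigl(|\varphi^j|+|d\varphi^j|\bigr).
\]
A function is \emph{even admissible} if it has finite norm and is a limit, in this
seminorm, of even polynomials. \emph{Odd admissible} functions are defined
likewise. By the Weierstrass theorem, a smooth function of $x$ and of admissible
functions is even (odd) admissible if it is invariant (changes sign) when $x$ and
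the odd arguments change sign. Admissible functions remain so when the tower is
extended. We may also replace $t$ by an odd power of $t$ everywhere. This gives a
tower with the same norms, and we call it a \emph{reparametrisation}.

\begin{lemma}\label{basic}
\begin{enumerate}[i)]
\item If $\varphi$ is a polynomial of finite norm, then
$t\partial_t\varphi=O(t^\gamma)$ for some $\gamma>0$. After a reparametrisation,
$t\partial_t\varphi=O(t^2)$.
\item Let $a$ and $\Delta$ be polynomials, each even or odd, with $\Delta$ nowhere
zero on the sheets. If $a/\Delta$ has finite norm, it is admissible on an
extension of the tower with the same sheets.
\end{enumerate}
\end{lemma}

\begin{proof}
i) Choose a semialgebraic curve $x(t)$ on which $|\partial_t\varphi^j|$ is maximal.
Both $x(t)$ and $\varphi^j(x(t),t)$ are bounded Puiseux series, so $t\,d/dt$ takes
them to $O(t^\gamma)$. Apply the chain rule.

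ii) Add the equation $r^3+t^{-2B}(\Delta^2r-a\Delta)=0$. It has one real root and no
real critical point, and $\norm{r-a/\Delta}=0$ for large $B$.
\end{proof}

\subsection{Embedding a tower}

\begin{lemma}\label{embed}
Given a tower and $B\ge3$, there are a polynomial $P(X,z)$ with $P(0,z)$ a power of
$z$, and elements $\tilde r_c\in\cA[z]$ of the same parity as $r_c$, such that for
small $t>0$ and $|z|\le1$:
\begin{enumerate}[i)]
\item The zeros of $P$ are simple in $z$ and form graphs $z=z_j(x,t)$, one for each
sheet. The functions $z_j$ and $\tilde r(x,t,z_j)-r^j$ are $O(t^B)$, together with
their first derivatives in $(x,t)$.
\item At each point where $P\ne0$ there is a vector $\xi=t\partial_t+a\partial_z$
with $|a|\le1$, $az\ge-t^2/2$ and $\xi P/P\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the empty tower take $P=z$ and $a=z$. Suppose we add an equation $E$, monic of
degree $d$ in a new variable $r$. Let $E^j(x,t,r)$ be its value on the old sheet
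$j$. For some $L$ depending only on the tower,
\begin{equation}\label{robust}
|E^j|+|\partial_rE^j|\ge t^L(1+|r|)^d,\qquad
|t\partial_tE^j|\le2C|E^j|+t^{-L}|\partial_rE^j|.
\end{equation}
The second inequality holds because, for fixed $t$, the function
$|t\partial_tE^j|-2C|E^j|$ is negative near the critical points and for large $|r|$.

Take $P$ and $\tilde r$ for the old tower, with an exponent $B'\gg B+L$. Then take
$\delta=t^M$, with $M$ very large and of the parity of $r$. Represent $r$ by
$P/\delta$ and put
\[
\widehat P=\delta^dE(x,t,\tilde r,P/\delta).
\]
This is a polynomial in $(X,z)$, equal to $P^d$ when $X=0$.

Where $|P|\ge\delta^{1/3}$ we have $\widehat P=P^d(1+e)$, with $e$ and its first
derivatives $O(\delta^{1/4})$. So $\widehat P\neq0$ there, and the old vector $\xi$
satisfies ii) since $d\ge3$.

The region $|P|\le\delta^{1/3}$ is a disjoint union of slabs around the graphs
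$z_j$. On each slab $(x,t,r)$ are coordinates, where $r=P/\delta$. In these
coordinates
\begin{equation}\label{slab}
z-z_j\ \text{ and }\ \tilde r-\tilde r|_{z=z_j}\ \text{ are }O(\delta^{1/4}),
\text{ with their first derivatives.}
\end{equation}
Hence $\widehat E=\delta^{-d}\widehat P$ differs from $E^j$ by
$O(t^{B'/2}(1+|r|)^d)$, with first derivatives. Statement i) follows from
\eqref{robust} and the implicit function theorem. By \eqref{robust} we also have
$|t\partial_t\widehat E|\le(2C+1)|\widehat E|+2t^{-L}|\partial_r\widehat E|$. So
there is a vector $\xi=t\partial_t+b\partial_r$ with $|b|\le2t^{-L}$ and
$|\xi\widehat E|\le(2C+1)|\widehat E|$. Then
$\xi\widehat P/\widehat P\ge dM-2C-1\ge1$, while $z$ and $\xi z$ are $O(t^3)$.
\end{proof}

\subsection{From towers to singularities}

\begin{proposition}\label{realise}
Let $A$ be a regular layer and $\cK$ a compact set of trivial layers, all equal to
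$wx'$ for $|w|\ge R$. There is $\eta>0$ with the following property.

Let $\Psi=(\Psi_1,\dots,\Psi_s)$ be admissible functions on a tower, and let
$\iota$ be the involution of $\R^s$ changing the signs of the odd ones. Let $G$ be
a smooth family of layers parametrised by $\R^s$, with the same $R$ and with
$G\circ\iota=G^\theta$. Suppose that for small $t$ the layer
\[
(x,w)\longmapsto G\bigl(\Psi^j(x,t)\bigr)(x,w)
\]
is $\eta$-close in $C^1$ to $A$ for one sheet $j$, and to a member of $\cK$ for all
the others. Then Theorem~\ref{main} holds for the closure of $A$.
\end{proposition}

\begin{proof}
The map $(1+w^2)(G-wx')$ is smooth for $w\in\R\cup\{\infty\}$. Approximate it in
$C^1$ by a polynomial in $x$, $\Psi$, $1/(1+w^2)$ and $w/(1+w^2)$ with the same
symmetry, and then replace $\Psi$ by polynomials on the tower. We obtain
\[
G_1=wx'+(1+w^2)^{-q}\sum_{i=0}^{2q-2}c_iw^i,
\]
where $c_i$ is an $\R^k$-valued polynomial of finite norm, even or odd according as
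$-\theta^{i+1}$ is $1$ or $-1$. On each sheet, and for each small $t$, there is a
layer $L^j\in\cK\cup\{A\}$ such that $G_1-L^j$ and its first derivatives in $(x,w)$
are at most $C_R\,\eta/(1+w^2)$. We choose $\eta$ so that all maps satisfying twice
this bound are uniformly regular. This is possible by compactness for $|w|\le R$,
and because $wx'$ is regular on each $H\times\{w\}$ for $|w|\ge R$.

Apply Lemma~\ref{embed} with $B$ large, and put $\tilde c_i=c_i(x,t,\tilde r)$. Take
$\delta=t^M$, with $M$ very large and $(-1)^M=\theta$, and define
\begin{equation}\label{deff}
f=(P^2+\delta^2)^q\,P\,X'+t\sum_i\tilde c_i\,P^i\delta^{2q+1-i}.
\end{equation}
Every term is even, so $f$ is a polynomial in $(X,z)$. Put $w=P/\delta$ and
$\rho=|(X,z)|$. We claim that near the origin:
\begin{enumerate}[a)]
\item the restriction of $f$ to each sphere $\s_\rho$ is regular;
\item at each point off $V$ there is a vector $\xi$ such that $\xi\rho>0$ and
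$df(\xi)$ is a positive multiple of $f$.
\end{enumerate}

\noindent\textbf{Case 1:} $|P|\ge\delta^{1/3}$. Here $f=P^{2q+1}(X'+e)$, where $e$
and its first derivatives are $O(\delta^{5/6})$. This includes the axis $X=0$,
which lies in $V$. Since $X'$ is regular on spheres, a) holds. The vector of
Lemma~\ref{embed} takes $X'$ to $X'$, and a correction of size $O(\delta^{5/6})$
gives a vector $\xi$ with $\xi(X'+e)=X'+e$. The correction changes $\xi P/P$ by
$O(\delta^{1/2})$. Hence $\xi P/P>0$ and $\xi(\rho^2)\ge t^2-O(\delta^{5/6})>0$, which
proves b).

\medskip
\noindent\textbf{Case 2:} $|P|\le\delta^{1/3}$. On each slab we have coordinates
$(x,t,w)$, and
\[
f=\delta^{2q+1}\,t\,(1+w^2)^q\,\widetilde G,
\]
where $\widetilde G$ is $G_1$ with $\tilde c_i$ in place of $c_i$. By
Lemma~\ref{embed} and \eqref{slab}, both $z$ and $\tilde c_i-c_i^j$ are
$O(t^{B/2})$, with first derivatives. So $\s_\rho$ is a graph
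$t=\rho+O(\rho^{B/2})$ in the $C^1$ sense. On it, $\widetilde G$ satisfies twice the
above bound, for the layer $L^j$ belonging to $t=\rho$. This gives a). By
Lemma~\ref{basic}, $t\partial_t\widetilde G\to0$. By uniform regularity there are
$\xi_1=o(1)$, tangent to $H\times\R$, and $a=o(1)$, such that
$\xi=t\partial_t+\xi_1$ satisfies $\xi\widetilde G=a\widetilde G$. Then
$\xi f=\bigl((2q+1)M+1+o(1)\bigr)f$ and $\xi(\rho^2)=2t^2+o(t^2)$, which gives b).

\medskip
Statements a) and b) imply {\bf i)} and {\bf ii)} of Theorem~\ref{main}. A partition
of unity makes $\xi$ a vector field off $V$. Its flow preserves $f/|f|$ and
increases both $|f|$ and $\rho$, which gives {\bf iv)} as in \cite[\S11]{Mi}.

It remains to identify $f|_{\s_\rho}$. Let $g$ be the map on $\s_\rho$ equal to
$\delta tL^j(x,w)$ on the slab $j$ and to $PX'$ elsewhere. By the estimates in the
two cases, the segment from $f/(P^2+\delta^2)^q$ to $g$ consists of regular maps.
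So $f|_{\s_\rho}$ is equivalent to $g$. Up to a positive factor, $g$ is obtained by
stacking the layers $L^j$ along the meridians, in alternating directions, with
zones where $g=\pm x'$ between them. We may replace each trivial layer by a linear
one. Above the layer $A$ the map then has the form $M(z)x$, for a path of
surjective matrices joining $x\mapsto\pm x'$ to $x\mapsto\pm x'$. Write
$M(z)=M(z_0)N(z)$, where $N$ is a path in $GL_m(\R)$ from the identity to a rotation,
constant near its ends. The map $(x,z)\mapsto(N(z)x/|N(z)x|,z)$ is a diffeomorphism,
smooth at the pole, which makes $M$ constant. We do the same below $A$. Hence $g$ is
equivalent to the closure of $A$. Composing $f$ with a reflection if necessary, we
obtain {\bf iii)}.
\end{proof}

\section{The slow tower}\label{s:slow}

\subsection{The zigzag equation}

Let $Z$ be an odd real polynomial of degree at least $3$ whose derivative $Z'$ has
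only simple complex roots. We use the equation
\begin{equation}\label{zig}
E=(Z(r)-y)\,Z'(r)^4-\tau^2Z''(r)=0,
\end{equation}
and put $\mu=\tau/Z'(r)^2$. At a solution, $Z(r)-y=\mu^2Z''(r)$.

\begin{lemma}\label{zigzag}
There is $\tau_0>0$ such that the following hold for $0<\tau\le\tau_0$.
\begin{enumerate}[i)]
\item The real roots of $E$ are simple. There is one in each component of
$\{Z'\ne0\}$, and as $y$ runs through $\R$ it runs diffeomorphically through that
component. The function $\mu^2$ is a polynomial in $r,y,\tau^2$.
\item Let $y$ be a bounded even or odd polynomial on a tower, and $\tau$ an odd one,
with $t\partial_ty=O(\tau^2)$ and $t\partial_t\tau=O(\tau)$. Then \eqref{zig} extends
the tower, with $r$ of the parity of $y$, and $t\partial_tr=O(Z'(r))$.
\item If moreover $\tau=t$ and $\norm y<\infty$, then $\mu^2$ and $\mu^3$ are
polynomials of finite norm. If $y$ is odd, and $\psi$ is an odd smooth function
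which is constant near each critical point of $Z$ and has $|\psi'|\le\eta|Z'|$, then
$\psi(r)$ is odd admissible and $|d\psi(r)|\le2\eta|dy|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $\tau$, all real $r$ and some $c>0$, we have
\begin{equation}\label{identity}
Z'\,\partial_rE-4Z''E=Z'^6+\tau^2(4Z''^2-Z'Z''')\ \ge\ \tfrac12Z'^6+c\tau^2.
\end{equation}
So the real roots are simple. The function $y=Z-\tau^2Z''/Z'^4$ is therefore monotone
on each component, and it is infinite at both ends. Choose polynomials $a,b$ with
$aZ''+bZ'^4=1$. Then
\[
\mu^2=a(Z-y)+b\tau^2,\qquad\mu=a(Z-y)Z'^2/\tau+b\tau Z'^2.
\]
This proves i).

In ii), the roots and the critical points of $E$ are bounded, and at them
$t\partial_tE=O(\tau^2)$. By \eqref{identity}, $|E|\ge c'\tau^2$ at the critical
points and $Z'\partial_rE\ge c\tau^2$ at the roots. Both assertions follow.

In iii), $\mu$ is a bounded polynomial. From $\partial_rE\,dr=Z'^4dy$ and
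\eqref{identity} we get $|Z'dr|\le2|dy|$ and $|dr|\le|Z'|^5|dy|/(ct^2)$. The second
bound shows that $d(\mu^2)$ and $d(\mu^3)$ are bounded. The first gives the estimate
for $d\psi(r)$. It also shows that $\psi(r)$ is approximated in norm by
$\int_0^rZ'g$, where $g$ is an even polynomial uniformly close to $\psi'/Z'$.
\end{proof}

\begin{lemma}\label{stairs}
For $0<\eta<1$ there are such a $Z$, positive on $(0,\infty)$ and with a first
positive critical point $a_1$, and an odd non-decreasing smooth function $\psi$,
constant near $0$ and near each critical point, such that
\[
0<\psi(a_1)\le\eta,\qquad|\psi'|\le\eta|Z'|,\qquad
|\psi-Z|\le\eta\ \text{ where }|Z|\le2.
\]
\end{lemma}

\begin{proof}
Take an odd Morse function whose value at the $i$-th positive critical point $a_i$
is $i\eta^2/16+\eta/2$ for $i$ odd and $i\eta^2/16+\eta/4$ for $i$ even. Stop at an
even $i$ for which this exceeds $3$. Put $\psi(a_i)=i\eta^2/16$, and keep $\psi$
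constant after the last one. Consecutive critical values differ by more than
$\eta/8$, so $\psi$ can be interpolated as required. There is room to replace the
Morse function first by a polynomial: approximate it in $C^2$ on a large interval,
and add a small multiple of a high odd power to keep it monotone outside.
\end{proof}

\subsection{A slowly varying substitute for the identity}

The next proposition provides a map $v$ which is almost constant on each sheet, and
yet is close to $x$ wherever a certain positive odd function is small.

\begin{proposition}\label{slow}
Let $0<\nu<1/20$. There are points $(s_a,u_a)\in[0,1]\times H$ for
$a=\pm1,\dots,\pm h$, with $(s_{-a},u_{-a})=(s_a,-u_a)$, and a tower carrying:
\begin{itemize}
\item an index $a(j)\in\{0,\pm1,\dots,\pm h\}$ for each sheet $j$;
\item odd admissible maps $v$ to $\R^m$ and $\psi$ to $\R^h$;
\item a positive odd polynomial $\sigma$ of finite norm;
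\item a smooth partition of unity $\pi_a(\psi)$, $|a|\le h$, with
$\pi_a(-\psi)=\pi_{-a}(\psi)$.
\end{itemize}
Call a point of the sheet $j$ \emph{adapted} if $|x-u_a|\le\nu$ for every $a\ne0$
such that $\pi_a\ne0$ there or $a=a(j)$. Then for small $t$:
\begin{enumerate}[i)]
\item $|dv|\le\nu$. Exactly one sheet has index $0$, and $|v|\le\nu$ on it. On a sheet
of index $a\ne0$ we have $|v-s_au_a|\le6\nu$.
\item Every point of the sheet $j$ where $\pi_{a(j)}\ne1$ is adapted.
\item For some $\sigma_0>0$, every point where $\sigma\le\sigma_0$ is adapted and
satisfies $|v-x|\le4\nu$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take finitely many smooth functions $\varphi\ge0$ on $H$, each supported within
$\nu$ of a point $u$, with $\sum(\varphi(x)+\varphi(-x))=1$. Divide them by an integer
$l\ge1/\nu$ and repeat the list $l$ times. This gives $(\varphi_c,u_c)$ for
$c=1,\dots,h$. Put $s_c=i/l$ if $c$ belongs to the $i$-th copy, and
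$\chi_c(x)=\varphi_c(x)-\varphi_c(-x)$. Then
\begin{equation}\label{partial}
\sum_{b<c}\chi_b(x)u_b\quad\text{and}\quad\sum_{b\le c}\chi_b(x)u_b
\quad\text{are within $2\nu$ of }s_cx.
\end{equation}

We add one variable $r_c$ for each $c$, and choose numbers $e_c>0$, starting with
$e_1=1$. Suppose that $r_b,\mu_b$ for $b<c$, and $e_c$, are defined. Call a point
\emph{$c$-close} if $\sum_{b<c}\mu_b^2\le2e_c$. Let $\kappa_c$ be a cut-off function
equal to $1$ on $[0,e_c]$ and to $0$ on $[2e_c,\infty)$. The function
\[
y_c^0=\chi_c(x)\,\kappa_c\Bigl(\sum_{b<c}\mu_b^2\Bigr)
\]
is odd admissible. Take $Z_c,\psi_c$ from Lemma~\ref{stairs}, with
$\eta=\nu/(2h(\norm{y_c^0}+1))$. Take $0<\gamma_c\le\nu/h$ such that $Z_c\ge\gamma_c$
wherever $\psi_c>0$, and an odd polynomial $y_c$ with $\norm{y_c-y_c^0}<\gamma_c/3$.
Reparametrise so that $t\partial_ty_c=O(t^2)$, and add the equation \eqref{zig} with
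$Z_c$, $y_c$ and $\tau=t$. Finally choose $e_{c+1}\le e_c/2$ so that
$\mu_c^2\le2e_{c+1}$ implies $|Z_c(r_c)-y_c|\le\gamma_c/3$.

From now on $\psi_c$ stands for $\psi_c(r_c)$. By Lemma~\ref{zigzag},
$|d\psi_c|\le\nu/h$. We say that a sheet is \emph{central at $c$} if $r_c$ lies in the
component $(-a_1,a_1)$ of $\{Z_c'\neq0\}$. We have two facts.
\begin{enumerate}[(A)]
\item At a $c$-close point, for every $b<c$, we have $|\psi_b-\chi_b(x)|\le2\nu/h$, and
$\pm\psi_b>0$ implies $|x-u_{\pm b}|\le\nu$.
\item On a sheet which is central at $c$ we have $|\psi_c|\le\nu/h$. If $\pm\psi_c>0$
at a point of it, the point is $c$-close and $|x-u_{\pm c}|\le\nu$.
\end{enumerate}
For (A), note that $\kappa_b=1$ at such a point, so
$|Z_b(r_b)-\chi_b(x)|\le2\gamma_b/3$. For (B), suppose $\psi_c>0$. Since $Z_c''<0$ near
$a_1$, we have $y_c=Z_c-t^2Z_c''/Z_c'^4\ge\gamma_c-O(t^2)$. Hence $y_c^0>0$. The other
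sign is symmetric.

Put $a(j)=0$ if the sheet $j$ is central at every step. Otherwise put $a(j)=\pm c$,
where $c$ is the last step at which it is not central and $\pm$ is the sign of $r_c$.
Let $\vartheta_c$ be a smooth function of $\psi_c$ with values in $[0,1]$, equal to $0$
for $\psi_c\le0$ and to $1$ for the values taken when $r_c\ge a_1$. Let $\vartheta_{-c}$
be the same function of $-\psi_c$, and $\vartheta_0=1$. Define
\[
\pi_a=\vartheta_a\prod_{b>|a|}(1-\vartheta_b-\vartheta_{-b}),\qquad
v_0=\sum_c\psi_cu_c,\qquad\sigma=\sum_c\mu_c^3.
\]

On the sheet $j$ we have $\vartheta_{a(j)}=1$. So any other index $a$ with $\pi_a\ne0$
is of the form $\pm b$, with $b>|a(j)|$ and $\pm\psi_b>0$. By (B) the point is then
$b$-close, and by (A) and (B) it is adapted. This proves ii). Moreover (A), (B) and
\eqref{partial} give, at such a point,
\begin{equation}\label{five}
|v_0-s_au_a|\le5\nu\quad\text{for all $a\ne0$ with $\pi_a\ne0$ or $a=a(j)$.}
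\end{equation}
If $\sigma$ is small enough, the point is $(h+1)$-close. Then (A) gives
$|v_0-x|\le4\nu$, and again the point is adapted and satisfies \eqref{five}.

For $a\ne0$, let $\varrho_a$ be a smooth $1$-Lipschitz map of $\R^m$ into the ball of
radius $6\nu$ about $s_au_a$, which is the identity on the concentric ball of radius
$5\nu$. Arrange that $\varrho_{-a}(-v)=-\varrho_a(v)$, and put $\varrho_0=\mathrm{id}$.
Then $v=\sum_a\pi_a\varrho_a(v_0)$ is odd admissible. By \eqref{five} it equals
$\varrho_{a(j)}(v_0)$ on the sheet $j$. Statements i) and iii) follow.
\end{proof}

\section{The sheets attached to a cobordism}\label{s:cob}

\subsection{A real analogue of Belyi's theorem}

The following statement, proved in the Appendix, presents a manifold by triangular
equations which degenerate only over the hyperplanes $p_i=\pm1$.

\begin{proposition}\label{belyi}
Let $W$ be the complement of a point in a closed connected non-orientable
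$m$-manifold, and let $W_1\subset W$ be compact. Let $R_0>2$ and
$\Omega=\{p\in[-R_0,R_0]^m: p_i\ne\pm1\text{ for all }i\}$. There are a proper
embedding $W\subset\R^N$, with coordinates $r=(r_1,\dots,r_N)$, and real polynomials
\[
E_i(p_i,r_1,\dots,r_i)\quad(i\le m),\qquad E_{m+1}(r_1,\dots,r_{m+1}),
\]
each of odd degree at least $3$ and with constant leading coefficient in its last
variable, such that:
\begin{enumerate}[i)]
\item The coordinates on $W$ are integral over $\R[r_1,\dots,r_m]$. The projection
$(r_1,\dots,r_m)\colon W\to\R^m$ maps $W_1$ into $[-1,1]^m$, and is a diffeomorphism
over the complement of this cube.
\item For $p\in\Omega$, the real roots of the successive equations are simple. Each
real solution is the projection of a unique point $r\in W$, given by rational
functions of it whose denominators do not vanish. This point depends on $p$ by a local
diffeomorphism, and solves the equations for no other $p\in\R^m$. We have $|r_i|<1$ if
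$|p_i|<1$, and $|r_i-p_i|\le1/8$ if $|p_i|>1$.
\item After substituting any real solution of the earlier equations as a function of
$p\in\Omega$, we have $|(1-p_l^2)\,\partial E_i/\partial p_l|\le C|E_i|$ for all $l$,
at all real critical points of $E_i$ in $r_i$.
\end{enumerate}
\end{proposition}

\subsection{A family of layers}\label{ss:family}

Let $A,\theta,S,\beta,\beta_0$ be as in Proposition~\ref{formal}. The Stiefel--Whitney
numbers of $\beta\colon\s^{m-1}\to\cE$ all vanish, so this map bounds \cite[\S17]{CF}.
Cap the cobordism with a disc, make it connected and non-orientable, and remove a point
near which the map is constant. We obtain a manifold $W$ as above and a map $\ell$ from
$W$ minus one point to $\cE$. It has class $\beta$ around that point, and it equals
$S_{u_0}$ outside a compact set $W_1$.

Let $\B\subset\R^m$ be the ball of radius $4\sqrt m$. For $y\in2\B$ and
$0<\lambda\le\lambda_1$, with $\lambda_1$ small, consider the system
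\begin{equation}\label{system}
\begin{gathered}
(Z(p_i)-y_i)Z'(p_i)^4=\lambda^2Z''(p_i)\quad(i=1,\dots,m),\qquad Z(p)=p^3-3p,\\
E_1=\dots=E_{m+1}=0.
\end{gathered}
\end{equation}
Here the $E_i$ come from Proposition~\ref{belyi}, with $R_0$ a bound for the $p_i$. The
real solutions form an odd number $J$ of sheets. To a solution we attach the vector
\[
\zeta=(\mu,p,r),\qquad\mu_i=\lambda/Z'(p_i)^2,\quad r\in W.
\]
The functions $\mu_i^2,p_i,r_i$ are integral over $\R[y,\lambda^2]$. So the closure
$\mathcal Y$ of the set of all $(y,\lambda,\zeta)$ is compact and has finite fibres over
the $(y,\lambda)$-space.

\begin{proposition}\label{family}
There are smooth even maps $y(v)\in\B$ and $\lambda(v)=\frac12\lambda_1\kappa(v)^2$ on
$\R^m$, where $\kappa$ is a cut-off function equal to $1$ for $|v|\le\frac12$ and to $0$
for $|v|\ge\frac34$, and a smooth family of layers $F(v,\zeta)$ defined for all
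$(v,\zeta)$, with the following properties. Put
\[
Y=\{(v,\zeta):|v|\le2,\ (y(v),\lambda(v),\zeta)\in\mathcal Y\},\qquad
Y_0=Y\cap\{|v|=1,\ \mu=0\}.
\]
\begin{enumerate}[i)]
\item $F(v,\zeta)\in\cE_{v/|v|}$ for $(v,\zeta)\in Y$ with $v\ne0$.
\item $F=A$ near one of the $J$ points of $Y$ over $v=0$, and $F=\Lambda$ near the others.
\item $F(v,\zeta)=S_{v/|v|}$ on a neighbourhood of $Y_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For fixed $\lambda>0$, each sheet embeds $\B$ in $W$. Mark the points of $W$ which come
from $p\in\{0,\pm\frac54\}^m$. These correspond to values of $y$ with all $|y_i|\le2$.
So there are $J$ marked points, one inside each embedded ball. By
Proposition~\ref{belyi}.ii), no point of $\mathcal Y$ over $\partial\B$ has a marked $r$,
even for $\lambda=0$.

The marked points and $W_1$ lie in the part $W_2$ of $W$ over $(-\frac32,\frac32)^m$,
which is connected and non-orientable. Modify $\ell$ by creating $(J-1)/2$ pairs of
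punctures in $W_2$, with local classes $\beta_0$ and $-\beta_0$. Move all the punctures
to the marked points, by an isotopy compactly supported in $W_2$. Using orientation
reversing loops, we can arrange that $\ell$ has class $\beta$ on the boundary of the
first ball and $\beta_0$ on the boundaries of the others. Base points do not matter,
since $\cE$ is a connected loop space.

Fix $y_*\in\partial\B$. After a homotopy compactly supported in $W_2$, we have
$\ell=S_{u_0}$ near the finitely many points $r$ which lie over
$(y,\lambda)=(y_*,0)$. Decreasing $\lambda_1$, the same holds over $(y_*,\lambda)$ for
all $\lambda$. The values of $\ell$ over $\partial\B\times[0,\lambda_1]$ form a compact
set. Choose a disc $D$ around $u_0$, disjoint from $-D$, such that for all $u\in D$ this
set lies in $\cE_u$ and $S_u=S_{u_0}$. Let $y_0\colon H\to\partial\B$ be smooth and even,
equal to $y_*$ outside $D\cup-D$, and of degree one on $D$. Take $y(v)=y_0(v/|v|)$ for
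$|v|\ge\frac14$, cut off to $0$ near the origin.

For $(v,\zeta)\in Y$ with $|v|\ge\frac12$, write $u=v/|v|$ and put
\[
F(v,\zeta)=\ell(r)\ \text{ if }u\in D,\qquad F(v,\zeta)=S_u\ \text{ otherwise.}
\]
This is continuous. Over $|v|\le\frac12$ the set $Y$ consists of $J$ disjoint balls. On
their boundaries $F$ is $S+\beta$ for one and $S+\beta_0$ for the others. The homotopies
of Proposition~\ref{formal} extend $F$ over these balls so that i) and ii) hold.

On $Y_0$ we have $Z(p_i)=y_i$ for all $i$, and $|y_i|\ge4$ for some $i$. For this $i$ we
get $|p_i|>2$ and $|r_i|\ge15/8$. So near $Y_0$ we have $\ell(r)=S_{u_0}$, which gives iii)
on $Y$. Finally, i) is an open condition. A partition of unity therefore replaces $F$ by a
smooth family defined everywhere, without changing the formulas in ii) and iii).
\end{proof}

The derivatives of $\zeta$ blow up as $\lambda\to0$. The next lemma removes this defect.

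\begin{lemma}\label{lipschitz}
For each $\eta_1>0$ there is a polynomial map $\hat\zeta=(\hat\mu,\hat p,\hat r)$ of
$(y,\lambda^2,\zeta)$ such that, on all sheets of \eqref{system},
$|\hat\zeta-\zeta|\le\eta_1$ and $\hat\zeta$ has bounded derivatives in $(y,\lambda)$. When
$\mu$ changes sign, so does $\hat\mu$, while $\hat p$ and $\hat r$ are unchanged.
\end{lemma}

\begin{proof}
Each coordinate $s$ of $\zeta$ satisfies a monic equation $Q(b,s)=0$, where
$b=(y,\lambda^2)$. Put $\hat s=\int_0^sQ^2g$, where $g(b,s)$ is a polynomial close to
$1/(Q^2+\eta')$. By Dini's theorem, $\int_0^s\eta'/(Q^2+\eta')$ tends to $0$ with $\eta'$,
uniformly on compact sets. So $\hat s$ is close to $s$. On the sheets
$\partial_s\hat s=0$, so the derivative of $\hat s$ along them is the bounded function
$\partial_b\hat s$. For $s=\mu_i$, take $Q$ and $g$ even in $s$.
\end{proof}

\section{The realisation theorem}\label{s:proof}

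\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that $n=k+1$. Then $K$ consists of two points, by the Euler characteristic if
$k=2$, and because the fibre is connected if $k\ge3$. The fibres are arcs joining these
points. They give polar coordinates in which $\phi$ is the fibration of a linear projection.

Now let $n\ge k+2$. By Lemma~\ref{closure}, the pair is given by the closure of a regular
layer $A$. Take $\theta$, $S$, $Y$ and $F$ as in Section~\ref{ss:family}. We produce the data
required by Proposition~\ref{realise}.

\medskip
\noindent\textbf{Step 1: local trivial families.}
Let $(s,u)\in[0,1]\times H$. For each of the finitely many points $(su,\zeta)$ of $Y$,
Lemma~\ref{complete} gives a trivial layer equal to $F(su,\zeta)$ on $U'\times\R$, where $U'$
is a neighbourhood of $u$. Let $T'(\zeta)$ be a smooth family of layers taking these values
at these points. Let $\chi$ be supported in $U'$ and equal to $1$ on a neighbourhood $U$ of
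$u$, and put
\[
T(v,\zeta)=\chi F(v,\zeta)+(1-\chi)T'(\zeta).
\]
Then $T(v,\zeta)=F(v,\zeta)$ on $U\times\R$ for all $(v,\zeta)$. Moreover, for some $e>0$, the
layer $T(v,\zeta)$ is trivial whenever $|v-su|\le e$ and
$\operatorname{dist}((v,\zeta),Y)\le e$.

By compactness there are finitely many such families, and $e_0>0$, such that every $(s,u)$ is
served by one of them with $e=e_0$ and with $U$ containing the $e_0$-ball about $u$. The
trivial layers involved form a compact set $\cK$, to which we add $\Lambda$. Let $\eta$ be
given by Proposition~\ref{realise}.

The set $Y_0$ is invariant under $(v,\mu)\mapsto(-v,-\mu)$. So we can choose $0<e_1<e_0$ with
the following two properties, for all $(v,\zeta)$ within $e_1$ of $Y$. If $|v|\le e_1$, the
point is in one of the neighbourhoods of Proposition~\ref{family}.ii), which we take disjoint.
If $\bigl||v|-1\bigr|\le e_1$ and $|\mu|\le3e_1$, the point and its image under this involution
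are in the neighbourhood of Proposition~\ref{family}.iii). Fix $\hat\zeta$ as in
Lemma~\ref{lipschitz}, with $\eta_1=e_1/2m$.

\medskip
\noindent\textbf{Step 2: the tower.}
Take the tower of Proposition~\ref{slow}, with $\nu$ small compared with all the previous
choices. Where $\kappa(v)\ne0$ we have $|v-x|>4\nu$, and so $\sigma>\sigma_0$. Hence
$\sqrt{\lambda(v)/|\sigma|}$ is an even admissible function. Approximating it by an even
polynomial $g$, we get $\norm{\sigma g^2-\lambda(v)}<\nu$. Choose also an even polynomial map $y$
with $\norm{y-y(v)}<\nu$. Reparametrise so that $t\partial_ty$ and $t\partial_t(\sigma g^2)$ are
$O(t^2)$, and put
\[
\lambda=t+\sigma g^2.
\]
This is an odd polynomial with $t\le\lambda\le\lambda_1$.

Add the equations \eqref{system} with this $y$ and $\lambda$, all the new variables being even.
The first $m$ equations extend the tower by Lemma~\ref{zigzag}.ii), which also gives
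$t\partial_tp_i=O(1-p_i^2)$. The others then satisfy \eqref{tame} by
Proposition~\ref{belyi}.iii). Each old sheet splits into $J$ sheets, which inherit its index.
By Lemma~\ref{lipschitz},
\begin{equation}\label{isslow}
|dv|+|d\hat\zeta|\le C\nu,
\end{equation}
with $C$ independent of $\nu$. After a further extension by Lemma~\ref{basic}.ii), the
components of $\hat\zeta$ are admissible, with $\hat\mu$ odd and the others even. Since
$\mathcal Y$ is compact, $(v,\hat\zeta)$ is within $e_1$ of $Y$ if $\nu$ is small.

\medskip
\noindent\textbf{Step 3: the layers.}
For $a\ne0$ let $T_a$ be the family of Step 1 which serves $(s_a,u_a)$, and put $T_0=F$. Let
$\Psi=(\psi,v,\sigma,\hat\zeta)$ and
\[
G_0(\Psi)=\sum_a\pi_a(\psi)\,T_a(v,\hat\zeta).
\]
At an adapted point of the sheet $j$, all the $T_a$ with $\pi_a\ne0$ or $a=a(j)$ agree with $F$
on $\{x\}\times\R$. So, by Proposition~\ref{slow}.ii), the layer which $G_0$ defines on this
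sheet is
\[
(x,w)\longmapsto T_{a(j)}\bigl(v^j(x,t),\hat\zeta^j(x,t)\bigr)(x,w).
\]
If $a(j)\ne0$, it is $O(\nu)$-close in $C^1$ to a member of $\cK$, by
Proposition~\ref{slow}.i) and \eqref{isslow}. For small $\nu$ the distance is less than $\eta$.
On the $J$ sheets of index $0$ the layer is $A$ for one sheet and $\Lambda$ for the others.

\medskip
\noindent\textbf{Step 4: the symmetry.}
Consider the odd linear function
\[
\varsigma=2e_1\sigma/\sigma_0+\sum_i\hat\mu_i
\]
of $\Psi$. Let $b$ be smooth, with $b(s)+b(-s)=1$ and $b(s)=1$ for $s\ge e_1$. Put
\[
G(\Psi)=b(\varsigma)\,G_0(\Psi)+b(-\varsigma)\,G_0(\iota\Psi)^\theta.
\]
Then $G\circ\iota=G^\theta$. We check that $G$ and $G_0$ define the same layers on the sheets.
This is clear at points where $\varsigma\ge e_1$. At the other points we have
$\sigma\le\sigma_0$ and $|\hat\mu|\le3e_1$, because $\sigma$ and the $\mu_i$ are positive. So
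such a point is adapted and $|v-x|\le4\nu$. With $u=v/|v|$, the choice of $e_1$ gives
\[
G_0(\Psi)=S_u\ \text{ on }\{x\}\times\R,\qquad
G_0(\iota\Psi)=S_{-u}\ \text{ on }\{-x\}\times\R.
\]
For the second equality we used $\pi_a(-\psi)=\pi_{-a}(\psi)$ and $u_{-a}=-u_a$. Since
$S_{-u}^\theta=S_u$, the layers $G(\Psi)$ and $G_0(\Psi)$ agree on $\{x\}\times\R$.

Proposition~\ref{realise} now applies, and \eqref{deff} is the required polynomial map.
\end{proof}

\section*{APPENDIX: Proof of Proposition \ref{belyi}}

We start with an inequality in one variable.

\medskip
\noindent\textbf{Claim:} \emph{Let $\Delta$ be a real polynomial of degree $d\ge1$, and put
$\Pi=\prod_{l=0}^{d-1}(\Delta^{(l)})^{q^l}$, with $q=2d^4$. If $r\in\R$ is at distance
$\varrho>0$ from the complex roots of $\Pi$, then $-(\Pi'/\Pi)'(r)\ge1/(2\varrho^2)$.}

\begin{proof}[Proof of Claim]
The left side is a sum of at most $d^2$ terms $q^l/(r-a)^2$, where $a$ is a root of
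$\Delta^{(l)}$. Let $T\ge\varrho^{-2}$ be their largest modulus. If a polynomial of degree at
most $d$ has two roots in a disc, its derivative has one in the concentric disc $d$ times as
large \cite[\S23]{Ma}. Apply this to a non-real $a$ and its conjugate, in the disc centred at
$r$. It shows that the term of $a$ has modulus at most $d^2T/q=T/(2d^2)$. So the largest term
comes from a real root. The terms of real roots are positive, and the sum is at least $T/2$.
\end{proof}

\noindent\textbf{Step 1: an algebraic model.}
By the Nash--Tognoli theorem \cite[\S14.1]{BCR}, the closed manifold is a non-singular real
algebraic set $W_0\subset\R^N$. Put the removed point at $0$, and identify $W$ with the image of
$W_0\setminus\{0\}$ under inversion. Then $W\cup\{0\}$ is algebraic, and the complex Zariski
closure $W_\C$ of $W$ is irreducible. Near infinity, $W$ is the graph of a function on $T_0W_0$
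whose derivative tends to zero.

In generic linear coordinates, $(r_1,\dots,r_m)$ is finite on $W_\C$ and injective on $T_0W_0$,
and $r_{m+1}$ generates the function field over $\R(r_1,\dots,r_m)$. In particular the projection
of $W$ is a diffeomorphism outside a compact set. Let $E_{m+1}$ be the minimal polynomial of
$r_{m+1}$. Where its discriminant is non-zero, $W_\C$ is isomorphic to $\{E_{m+1}=0\}$, the other
coordinates having the discriminant as denominator. The real points there are not isolated, so
they belong to $W$. The degree of $E_{m+1}$ is odd, since there is one real root over a generic
distant point. It is not $1$, since $W$ is not orientable.

\medskip
\noindent\textbf{Step 2: the equations.}
We define $\Delta_i,\Pi_i,Q_i\in\R[r_1,\dots,r_i]$ by descending induction, starting from
$Q_{m+1}=E_{m+1}$. Let $\Delta_i$ be a non-constant multiple of the discriminant of $Q_{i+1}$ in
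$r_{i+1}$. After a linear change of $r_1,\dots,r_i$ it is monic in $r_i$. Form $\Pi_i$ from it as
in the Claim, and let $Q_i$ be the product of the distinct irreducible factors of $\Pi_i$,
normalised to be monic in $r_i$.

Rescale $r_1$, then $r_2$, and so on, so that i) holds and so that all complex roots of $Q_i$
have modulus at most $1/4$ when $|r_1|,\dots,|r_{i-1}|\le R_0+2$. For a small constant $\eta>0$,
dropping the index $i$, put
\[
\omega=1-\eta\,\frac{\partial_r\Pi}\Pi,\qquad
G=(1-p)(1+r)\,\omega^2-(1+p)(1-r),\qquad E=Q^2G.
\]
Since $Q\omega$ is a polynomial, monic in $r$, so is $E/2$. Its degree is $2\deg Q+1$.

\medskip
\noindent\textbf{Step 3: the real roots.}
Suppose that the earlier variables are real and that $Q$ has simple roots $a_j$, which is the
case when $Q_{i-1}\ne0$. Then $\partial_r\Pi/\Pi=\sum n_j/(r-a_j)$, with bounded positive integers
$n_j$. At a root of $Q$,
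\begin{equation}\label{atroot}
E(a_j)=(1-p)(1+a_j)\,\eta^2n_j^2\prod_{l\ne j}(a_j-a_l)^2\ne0.
\end{equation}
So $Q_i\ne0$ at the roots of $E_i$, and the induction on $i$ can continue.

For complex $r$ with $|r|\ge\frac12$ we have
\begin{equation}\label{outer}
G=2(r-p)+O(\eta),\qquad\partial_rG=2+O(\eta).
\end{equation}
For $|r|<1$ write
\begin{equation}\label{inner}
G=(1-r)(1+p)\Bigl(\frac{1-p}{1+p}\,\Theta^2-1\Bigr),\qquad
\Theta=\omega\sqrt{\frac{1+r}{1-r}}.
\end{equation}
Let $r$ be real with $|r|\le\frac34$, and let $\varrho=\min_j|r-a_j|>0$. By the Claim, for small
$\eta$,
\begin{equation}\label{monotone}
\sqrt{\frac{1-r}{1+r}}\;\partial_r\Theta=\partial_r\omega+\frac\omega{1-r^2}
\ge\frac\eta{2\varrho^2}+1-\frac{C\eta}\varrho\ge\frac\eta{4\varrho^2}.
\end{equation}
By \eqref{outer} and \eqref{monotone} the real roots are simple.

The signs of the two terms of $G$ show that a real root has $|r|<1$ if $|p|<1$, and $|r|\ge1$ if
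$|p|>1$. In the second case $r=p+O(\eta)$ by \eqref{outer}. Where $Q\ne0$, the function $G$ is
affine in $p$ and not identically zero. So $p$ is a smooth function of the solution. With Step 1,
this proves ii).

\medskip
\noindent\textbf{Step 4: the estimate.}
For $p\in\Omega$ let $P_c$ be the polydisc $|\tilde p_l-p_l|\le c\,|1-p_l^2|$ in $\C^m$. We prove
iii) by induction on $i$, together with the following statement: for some $c>0$ independent of
$p$, each real solution $(r_1,\dots,r_i)$ extends holomorphically to $P_c$, with
$|r_l|\le R_0+2$ and $Q_l\ne0$ for $l\le i$.

Assume this for $i-1$. The roots $a_j$ of $Q=Q_i$ are then holomorphic and distinct on $P_c$. Their
differences are integral over $\R[p]$, of bounded degree. So on each complex line a difference is
constant, or takes no value more than a bounded number of times. In particular the image of its
logarithm contains no large disc. By Bloch's theorem we get, on $P_{c'}$ with $c'\ll c$,
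\begin{equation}\label{differences}
(a_j-a_l)(\tilde p)=(a_j-a_l)(p)\,\bigl(1+O(c')\bigr).
\end{equation}
Also $a_j(\tilde p)=a_j(p)+O(c')$, by Cauchy's inequality.

Let $i\le m$, and let $r$ be real with $Q(r)\ne0$. We construct a holomorphic function
$r(\tilde p)$ on $P_{c'}$, with $r(p)=r$, along which $G$ and all the $r-a_j$ are multiplied by
factors $1+O(c')$. If $|r|\ge\frac34$, use \eqref{outer} to keep $G$ constant. If
$|r|\le\frac34$, let $a_0$ be a nearest root, at distance $\varrho$, and set
\[
r(\tilde p)=r+a_0(\tilde p)-a_0(p)+\varrho s,\qquad|s|\le\tfrac1{10}.
\]
Since $|a_0-a_j|\le2|r-a_j|$ at $p$, formula \eqref{differences} gives
\[
r(\tilde p)-a_j(\tilde p)=\bigl(r+\varrho s-a_j(p)\bigr)\bigl(1+O(c')\bigr).
\]
Hence $\varrho\,\Theta(\tilde p,r(\tilde p))=\varrho\,\Theta(p,r+\varrho s)+O(c')$. The function
$s\mapsto\varrho\,\Theta(p,r+\varrho s)$ is uniformly bounded, and its derivative at $0$ is
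uniformly bounded below by \eqref{monotone}. Moreover $1\pm\tilde p_i=(1\pm p_i)(1+O(c'))$. By
Rouch\'e's theorem there is a holomorphic $s(\tilde p)=O(c')$, with $s(p)=0$, which keeps
$\Theta\sqrt{(1-p_i)/(1+p_i)}$ constant. By \eqref{inner}, this is the required function.

If $r$ is a root of $E$, then $r(\tilde p)$ is its holomorphic extension, and $Q\ne0$ along it. If
$r$ is a critical point of $E$, Cauchy's inequality for
$E(\tilde p,r(\tilde p))=E(p,r)(1+O(c'))$ gives iii). If a critical point is a root $a_j$ of $Q$, we
use $r(\tilde p)=a_j(\tilde p)$ and \eqref{atroot} instead. Finally, for
$E_{m+1}=\prod_j(r-a_j)$ we use $r(\tilde p)=r+a_0(\tilde p)-a_0(p)$ and \eqref{differences}.
\qed

\end{document}
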